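\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ve}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bk}{\mathbf k}
\newcommand{\br}{\mathbf r}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Failure of the compressible Euler limit]{Failure of the compressible Euler limit of the Landau equation for colliding streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

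\begin{abstract}
The compressible Euler limit of the Landau equation has been justified for smooth flows, and it is expected to persist for weak solutions with shocks. We show that this expectation is false for well-prepared data in several space dimensions. Consider the classical Riemann problem in which two uniform streams collide at a large Mach number. We construct nonnegative solutions of the Landau equation with Coulomb potential, on a fixed torus and a fixed time interval, whose initial data converge in relative entropy to the Maxwellian of the Riemann data as the Knudsen number tends to zero. Their limit has no shock: the two streams pass through each other. It is a sum of two Maxwellians, and its moments are not a weak solution of the Euler system. The main step is the construction of exact, smooth, finely layered Euler flows near approximate flows for which the energy method loses an exponential factor. It rests on a polynomial estimate for the linearized Euler system which holds for most values of the layer thickness.
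\end{abstract}

\maketitle

\section{Introduction}
A collisional plasma with Knudsen number $\ve>0$ is described by the Landau equation
\begin{equation}\label{landau}
\partial_tF+v\cdot\nabla F=\frac1\ve Q(F,F)
\end{equation}
for the density $F\geq0$ of particles with position $(x,y,x_3)$ and velocity $v\in\R^3$. For Coulomb interactions,
\[
Q(G,F)=\nabla_v\cdot\{(\Phi*G)\nabla_vF-(\Phi*\nabla_vG)F\},\qquad
\Phi(v)=\frac1{|v|}\Big(I-\frac{v\otimes v}{|v|^2}\Big).
\]
As $\ve\to0$, the $H$-theorem pushes $F$ towards a local Maxwellian
\[
M_{[\rho,\bu,\theta]}=\rho(2\pi\theta)^{-3/2}e^{-|v-\bu|^2/(2\theta)}.
\]
If the convergence is strong and the velocity moments are controlled, the limiting parameters solve the compressible Euler system in the weak sense \cite{BGL}:
\begin{equation}\label{euler}
\begin{gathered}
\partial_t\rho+\dv(\rho\bu)=0,\qquad
\partial_t(\rho\bu)+\dv(\rho\bu\otimes\bu)+\nabla(\rho\theta)=0,\\
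\partial_t\big[\rho(\tfrac12|\bu|^2+\tfrac32\theta)\big]+\dv\big[\rho\bu(\tfrac12|\bu|^2+\tfrac52\theta)\big]=0.
\end{gathered}
\end{equation}
A central problem of the subject is to obtain this conclusion from assumptions on the initial data alone; see \cite{SR}. The standard assumption is that the data are well prepared, that is, converge to a local Maxwellian in relative entropy.

Let us recall what is known. For the cutoff Boltzmann equation, the limit towards smooth Euler flows goes back to Nishida \cite{Ni} and Caflisch \cite{Ca}; see also Guo--Jang--Jiang \cite{GJJ}. For \eqref{landau} it was proved by Duan--Yang--Yu \cite{DYY} near constant states, and by Lei--Liu--Xiao--Zhao \cite{LLXZ} through the Hilbert expansion. Results with shocks have been obtained in one space dimension. We mention Yu \cite{Yu}, Huang--Wang--Wang--Yang \cite{HWWY} for Riemann problems, and the recent preprint \cite{Gas} for data of bounded variation. Weak shock profiles for \eqref{landau} were constructed in \cite{ABN}. For the one-dimensional barotropic Navier--Stokes system, Kang--Vasseur \cite{KV} proved that weak shocks are stable in the inviscid limit under perturbations of the data measured in relative entropy.

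In several dimensions there have been warning signs. Convex integration yields many admissible weak solutions for Riemann data \cite{CDK,AKKMM}, but these solutions are not known to be limits of physical approximations. DiPerna--Majda \cite{DM} showed that oscillations which are present in the data may persist. Computations suggest that oscillations may also be created from strongly convergent data \cite{FKMT}, and that a thin filament of slow gas may destroy a planar shock \cite{El}.

In this paper we prove that the Euler limit fails for well-prepared data. The limiting datum is the one from the textbooks, two uniform streams which collide head on. Its classical solution consists of two shocks. We find solutions of \eqref{landau}, with uniformly bounded moments of all orders, along which the streams interpenetrate instead.

Section \ref{s2} introduces layered flows. The results and the strategy are in Section \ref{s3}. Section \ref{s4} constructs approximate solutions, and Section \ref{s5} contains the estimates for the linearized system. The theorems are proved in Section \ref{s6}. The appendix treats the limit $\ve\to0$ for one smooth flow of arbitrary size.

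\medskip
\noindent{\it Notations.} We write $\T=\R/2\pi\mathbb Z$, $\Omega_L=\T\times(\R/L\mathbb Z)^2$ and $e_1=(1,0,0)$. The relative entropy is $H(F|M)=\iint(F\log(F/M)-F+M)$. The $L^2$ norm and inner product are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. A quantity is \emph{polynomially bounded} if it is at most $\ell^{-C}$ when the layer thickness $\ell$ is small. We use the symbolic calculus, G\aa rding's inequality and the commutator estimates for classical pseudodifferential operators as in \cite{Ta}. Their constants depend polynomially on finitely many seminorms of the symbols and on the periods.

\section{Decomposition into layers}\label{s2}
A smooth solution of the isentropic system
\begin{equation}\label{isen}
\partial_t\rho+\dv(\rho\bu)=0,\qquad D\bu+\nabla\Pi=0,\qquad
D=\partial_t+\bu\cdot\nabla,\quad \Pi=\tfrac52\rho^{2/3},
\end{equation}
solves \eqref{euler} with $\theta=\rho^{2/3}$. The sound speed is given by $c^2=\rho\Pi'(\rho)$.

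We consider two-dimensional flows in $(x,y)$ which are $2\ell$-periodic in $y$ and invariant under the reflection $y\mapsto-y$. All perturbations below have the same symmetry. Suppose that the curves $y=\ell Y(t,x,\lambda)$ move with the fluid, where $Y_\lambda>0$ and $Y-\lambda$ is odd and $2$-periodic in $\lambda$. In the coordinates $(t,x,\lambda)$ we have $D=\partial_t+u\partial_x$ and $\bu=(u,\ell DY)$. With $\mu=\ell^2$, system \eqref{isen} becomes
\begin{equation}\label{layer}
\begin{gathered}
h_t+(hu)_x=0,\qquad \rho Y_\lambda=h,\\
Du+\partial_x\Pi+\mu Y_xD^2Y=0,\qquad \partial_\lambda\Pi+\mu Y_\lambda D^2Y=0.
\end{gathered}
\end{equation}
For $\mu=0$ the pressure is the same in all layers and $\rho=\int_0^1h\,d\lambda$. This is the compressible form of Benney's long wave equations \cite{Be}, written in the coordinates of Zakharov \cite{Za}.

Take two layers with masses $m_i$ and velocities $u_1>u_2$. Between them put a shear layer which carries the mass $\delta$ per unit of velocity, a so-called water bag \cite{BB}. The equations with $\mu=0$ then close:
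\begin{equation}\label{two}
\begin{gathered}
\partial_tm_i+\partial_x(m_iu_i)=0,\qquad
\partial_tu_i+u_i\partial_xu_i+\partial_x\Pi(\rho)=0,\qquad i=1,2,\\
\rho=m_1+m_2+\delta(u_1-u_2).
\end{gathered}
\end{equation}
For $\delta=0$ this is the two-fluid model with one pressure \cite{SW}. Its characteristic speeds $s$ solve
\begin{equation}\label{disp}
\Pi'(\rho)\Big\{\frac{m_1}{(u_1-s)^2}+\frac{m_2}{(u_2-s)^2}\Big\}=1.
\end{equation}
If $m_i>0$ and $u_1-u_2>2c$, the left side is less than one at $s=(u_1+u_2)/2$. There are then four distinct real roots, and the system is strictly hyperbolic.

\section{Main results}\label{s3}

\subsection{Failure of the compressible Euler limit}
Given $\rho_0,\theta_0,U>0$, define
\[
M^{\rm in}=M_{[\rho_0,Ue_1,\theta_0]}\quad(-\pi<x<0),\qquad
M^{\rm in}=M_{[\rho_0,-Ue_1,\theta_0]}\quad(0<x<\pi).
\]
The streams collide at $x=0$ and separate at $x=\pi$. We call a solution $F$ of \eqref{landau} strong if, for some $\kappa>0$, the function $e^{\kappa|v|^2}F$ and its space derivatives up to order two belong to $L^\infty_tL^2\cap L^2_tL^2_{\Omega_L}H^1_v$.

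\begin{theorem}\label{T1}
There is a constant $A_0$ with the following property. Let $U\geq A_0\sqrt{\theta_0}$. Then there is $T>0$ such that, for almost every $L>0$, there are $\ve_n\to0$ and nonnegative strong solutions $F^n$ of \eqref{landau} on $[0,T]\times\Omega_L\times\R^3$ with $\ve=\ve_n$ for which the following hold.
\begin{enumerate}
\item[(i)] $H(F^n(0)|M^{\rm in})\to0$. Each velocity moment of $F^n$ is bounded on $[0,T]\times\Omega_L$ uniformly in $n$.
\item[(ii)] $F^n$ and all its velocity moments converge weakly in $L^2$, and the limit is
\begin{equation}\label{limit}
F=M_{[m_1,u_1e_1,\theta]}+M_{[m_2,u_2e_1,\theta]},\qquad
\theta=\theta_0\Big(\frac{m_1+m_2}{\rho_0}\Big)^{2/3}.
\end{equation}
The moments of $F$ are continuous for $t>0$. For $|x|<\pi/2$, $F$ depends only on $(x/t,v)$. For small $|x|/t$ one has $m_1=m_2>0$ and $u_1=-u_2>0$, so $F$ is not a local Maxwellian there.
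\item[(iii)] The density, momentum and energy of $F$ are not a weak solution of \eqref{euler} on any subinterval of $(0,T)$.
\end{enumerate}
\end{theorem}

A Maxwellian with zero mass is understood to be zero. Near $x=\pi$ the limit is the classical pair of rarefaction waves with a vacuum between them. The failure occurs near $x=0$, where the density is bounded below.

\begin{remark}
The data $F^n(0)$ depend on $n$ and on $y$. Each stream is threaded by thin fast layers of the other one, whose total mass and energy tend to zero. The theorem makes no assertion about planar data, about the single datum $M^{\rm in}$, or about weak shocks. It is not quantitative: $\ve_n$ is chosen after the layer thickness.
\end{remark}

\subsection{Two-stream limits of smooth Euler flows}
We call a smooth solution of \eqref{two} with $\delta=0$ on $I\times\T$, where $I=[t_0,t_1]$ and $t_0>0$, \emph{admissible} if
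\begin{equation}\label{adm}
m_i>0,\qquad u_1-u_2>2c,\qquad \partial_x^2\Pi<\frac1{4t^2}.
\end{equation}
After a translation in time, the last condition always holds on a short interval.

\begin{theorem}\label{T2}
Let $(m_i,u_i)$ be admissible. For almost every $L>0$ there are smooth solutions $(\rho^n,\bu^n)$ of \eqref{isen} on $I\times\Omega_L$, independent of $x_3$, with $0<\rho^n\leq\max\rho+1$ and $|\bu^n|\leq\max|u_i|+1$, such that
\begin{equation}\label{young}
\Psi(\rho^n,\bu^n)(t)\overset{*}{\rightharpoonup}\sum_{i=1}^2\frac{m_i}{\rho}\Psi(\rho,u_ie_1)(t)
\quad\text{in }L^\infty(\Omega_L)
\end{equation}
for every continuous $\Psi$ and every $t\in I$.
\end{theorem}

\begin{remark}
Together with Lemma \ref{Lriem}, this gives bounded smooth solutions of the Euler system whose data converge strongly to the Riemann data, which form no shock on $[0,T]$, and whose weak limit is not a solution. The failure therefore extends to every approximation of \eqref{euler} which converges for each smooth solution.
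\end{remark}

\subsection{Strategy of the proof}
For \eqref{two} the collision has a continuous solution: each stream expands into the other through a rarefaction wave. We smooth this solution, interleave the streams in layers of thickness $\ell$, and obtain an approximate solution of \eqref{isen} with error $O(\ell^K)$ for any $K$.

The difficulty is to turn it into an exact solution. Its velocity gradient has size $1/\ell$, so the energy method loses $e^{C/\ell}$. One expects this loss to be real, because layered supersonic flows are unstable. We therefore leave the initial data free. By duality it is then enough to exclude perturbations which grow out of almost nothing and return to almost nothing.

The equation for the particle displacement is symmetric \cite{FR}, so such a perturbation is an approximate null vector of a quadratic form depending on $\mu$. We show that its vertical part dominates, and that the derivative of the form in $\mu$ is consequently positive on it. Null vectors for different values of $\mu$ are almost orthogonal with respect to this derivative. Since they also have polynomially bounded frequencies, only few values of $\mu$ admit them. Excluding parameters in this way is familiar from Wegner's estimate \cite{We} and from \cite{LSW}.

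\section{Basic estimates}\label{s4}

\subsection{The Riemann problem for two streams}
System \eqref{euler} is invariant under $(\rho,\bu,\theta)(t)\mapsto(a\rho,b\bu,b^2\theta)(bt)$. We may thus take $\theta_0=\rho_0^{2/3}$ with any convenient $\rho_0$, keeping $U/\sqrt{\theta_0}$ fixed.

\begin{lemma}\label{Lriem}
Let $U/\sqrt{\theta_0}$ be large. There are $T>0$ and uniformly bounded admissible solutions on intervals $[t_0,t_0+T]$, $t_0\to0$, with the following properties. After translation to $[0,T]$, the measures $m_1\delta_{u_1}+m_2\delta_{u_2}$ converge almost everywhere to a limit as described in Theorem \ref{T1}(ii), and in this limit $m_1m_2=0$ near $x=\pi/2$. At the initial time they converge almost everywhere to $\rho_0\delta_{-U\operatorname{sign}x}$.
\end{lemma}

\begin{proof}
\emph{Step 1: simple waves.} We work with bounded masses and $u_1-u_2\geq V$, where $V$ is large. The two roots of \eqref{disp} near $u_1$ are $s=u_1\mp w$, with
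\[
w^2=m_1\Gamma,\qquad \Gamma=\frac{\Pi'}{1-\Pi'm_2(s-u_2)^{-2}}.
\]
In terms of $\tau=\log m_1$, the corresponding simple waves solve
\[
\Pi_\tau=w^2,\qquad \partial_\tau u_1=\mp w,\qquad
\partial_\tau u_2=\frac{w^2}{s-u_2},\qquad
\partial_\tau\log m_2=\frac{w^2}{(s-u_2)^2}.
\]
Since $w\leq Cm_1^{1/3}$, they extend to $m_1=0$, where $s$ has a limit $s_*$. The velocities change by $O(1)$ along the wave.

Set $g=1+w_\tau/w$ and $\alpha=m_1/\rho$. Then $s_\tau=\mp wg$, and uniformly in the masses
\[
g=\tfrac32-\tfrac\alpha6+O(V^{-2}),\qquad g_\tau=-\tfrac16\alpha(1-\alpha)+O(V^{-2}).
\]
Hence $\Pi=P(s)$ along the wave, with $P'=\mp w/g$ and
\[
0<P''=\frac{g-1}{g^2}-\frac{g_\tau}{g^3}\leq\frac29+\frac9{512}+O(V^{-2})\leq\kappa_0<\frac14 .
\]
In particular $|P'(s)|\leq\kappa_0|s-s_*|$.

\smallskip
\emph{Step 2: smoothing.} Let $s(t,x)$ solve $s_t+ss_x=0$ with nondecreasing data at $t=0$, and put $d=|s-s_*|$. We choose
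\[
d(0,x)=d_0(x)=d_{\min}+(d_{\max}-d_{\min})\vartheta(\mp x/t_0).
\]
Here $\vartheta$ is a smooth nondecreasing log-concave function which equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. With $p=|d_0'|$, log-concavity gives $d_0d_0''\leq p^2+Cd_{\min}t_0^{-2}$. Along characteristics $|d_x|=p/(1+tp)$ and $d_{xx}=d_0''/(1+tp)^3$. Therefore
\begin{equation}\label{hardy}
\partial_x^2\Pi\leq\kappa_0\big(d_x^2+d(d_{xx})_+\big)
\leq\kappa_0\frac{p^2(2+tp)}{(1+tp)^3}+\frac{Cd_{\min}}{t_0^2}
\leq\frac{\kappa_0}{t^2}+\frac{Cd_{\min}}{t_0^2}.
\end{equation}

\smallskip
\emph{Step 3: assembly.} Write states as $(m_1,u_1,m_2,u_2)$. The system is invariant under the reflection of $x$ combined with the exchange of this state and $(m_2,-u_2,m_1,-u_1)$. Let $\epsilon>0$ be small.

At $x=0$ we place the state $(1,V,1,-V)$. To its right we place the wave $s=u_1-w$ on which $m_1$ decreases to $\epsilon$, and to its left the reflected wave. As $\epsilon\to0$, the right end state tends to a state $(0,u_1^+,\rho_0,-U)$. This defines $\rho_0$ and $U$. They depend continuously on $V$, with $\rho_0=1+O(V^{-2})$ and $U=V+O(V^{-1})$. Hence $U/\rho_0^{1/3}$ takes all large values.

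At $x=\pi$ we place the state $(\epsilon,V',\epsilon,-V')$, with $V'=U-3c(\rho_0)$. To its right we place the wave $s=u_1+w$ on which $m_1$ increases to $\rho_0$, and to its left the reflected wave. Along the former $m_2=O(\epsilon)$ and $\int w\,d\tau\to3c(\rho_0)$. Its end state thus tends to a state $(\rho_0,U,0,-u_1^-)$.

For small $T$ and $t_0\leq T$, the four waves are disjoint during $[t_0,t_0+T]$ and stay within $\pi/8$ of $0$ or $\pi$. It remains to join, on $(0,\pi)$, two states close to $(0,u_1^\pm,\rho_0,-U)$, and to reflect.

For this we use the variables $(r,u_1,m_2,u_2)$ with $r=\sqrt{m_1}$. The system is smooth up to $r=0$. The eigenvalues $u_1\mp r\sqrt\Gamma$ have smooth eigenvectors $(1,\mp2\sqrt\Gamma,O(r),O(r))$, and the other two are simple. So the system has a smooth symmetrizer up to $r=0$. At time $t_0$, interpolate between the two states on $[3\pi/8,5\pi/8]$ with a fixed cutoff function. The solution exists for a time independent of $\epsilon$ and $t_0$. If $T$ is small, it is constant near the four waves. As $\epsilon\to0$ it converges in $C^2$ to a solution with $m_1=0$, $m_2=\rho_0$ and $u_2=-U$.

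Since $d_{\min}\to0$ with $\epsilon$, estimate \eqref{hardy} gives \eqref{adm} when $\epsilon$ is small in terms of $t_0$. As $t_0\to0$ the waves converge to centered rarefaction waves, and at time $t_0$ the waves and the two middle states occupy a set of length $O(t_0)$.
\end{proof}

\subsection{The layered profile}
Fix an admissible solution. By strict hyperbolicity, for small $\delta>0$ the solution of \eqref{two} with the same data exists on $I$ and converges smoothly to the given one as $\delta\to0$. We fix such a $\delta$, for which \eqref{adm} and strict hyperbolicity persist. We denote the density of this solution by $\rho^0$ and put $\Pi^0=\Pi(\rho^0)$.

\begin{lemma}\label{Lfol}
There is a smooth function $\mathsf u(t,x,\beta)$, $0\leq\beta\leq1$, such that
\[
\mathsf u_t+\mathsf u\mathsf u_x+\Pi^0_x=0,\qquad \mathsf u_\beta>0,\qquad
\mathsf u|_{\beta=0}=u_2,\qquad \mathsf u|_{\beta=1}=u_1.
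\]
\end{lemma}

\begin{proof}
We solve backward from $t_1$. Along characteristics, $r=\mathsf u_x$ satisfies $\dot r=-r^2-\Pi^0_{xx}$, so it can only blow up to $+\infty$. The set of final values $(x,\mathsf u,r)$ without blow-up on $I$ is open, and it is preserved when $r$ is decreased. It contains $(x,u_i,\partial_xu_i)$. By \eqref{adm} and comparison with $1/(2t)$, it contains all points with $r\leq1/(2t_1)$.

Let $\phi$ be the positive part, evenly mollified at scale $\epsilon$, and let $p=(2\beta-1)(\max|u_i|+1)$. At $t_1$ take
\[
\mathsf u=(1-\epsilon)\{u_2+\phi(p-u_2)-\phi(p-u_1)\}+\epsilon\{(1-\beta)u_2+\beta u_1\}.
\]
At each point either $r=O(\epsilon)$, or $\mathsf u=u_i+O(\epsilon)$ and $r\leq\max(0,\partial_xu_i)+O(\epsilon)$ for some $i$. So there is no blow-up for small $\epsilon$. The derivative $\mathsf u_\beta$ solves the continuity equation and stays positive.
\end{proof}

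On the three thirds of $0\leq\lambda\leq1$, let $\beta(\lambda)$ equal $0$, $3\lambda-1$, $1$, and let $h^0$ equal $3m_2$, $3\delta\mathsf u_\beta$, $3m_1$, respectively. Put $u^0=\mathsf u(t,x,\beta(\lambda))$, and extend evenly and periodically in $\lambda$. This solves \eqref{layer} with $\mu=0$.

The linearization of this system is
\begin{equation}\label{lin0}
\begin{gathered}
\tilde u_t+(u^0\tilde u)_x+q_x=0,\qquad \tilde h_t+(u^0\tilde h+h^0\tilde u)_x=0,\\
q(t,x)=\Pi'(\rho^0)\Big\{\int_0^1\tilde h\,d\lambda+G(t,x)\Big\},
\end{gathered}
\end{equation}
with zero initial data. In the middle third $\tilde h=3\delta\partial_\beta\tilde u$, since both sides solve the same equation. Thus
\[
\int_0^1\tilde h\,d\lambda=\tilde m_1+\tilde m_2+\delta(\tilde u_1-\tilde u_2),
\]
and \eqref{lin0} reduces to the linearization of the strictly hyperbolic system \eqref{two}. It has a smooth solution $q$ for each smooth $G$. For $G=0$ its only solution with $q$ a distribution is zero.

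\subsection{Approximate solutions}
Let $\ell_0$ be a small power of $1/2$, and let $\ell_0\leq\ell\leq2\ell_0$. Denote by $\cC^0$ the families of functions which are bounded, uniformly in $\ell_0$, after any number of applications of $\partial_t$, $\partial_x$, $\ell_0^2\partial_\lambda$ and $\ell_0^2\partial_\mu$. Write $f\in\cC^1$ if $f,f_\lambda\in\cC^0$.

Mollify $\beta$ and $h^0(t_0)$ in $\lambda$ at scale $\ell_0^2$, and call the results $\beta^*$ and $h^*(t_0)$. Let $u^*=\mathsf u(t,x,\beta^*)$, let $h^*$ solve $h^*_t+(h^*u^*)_x=0$, and put $Y^*=\int_0^\lambda h^*/\int_0^1h^*$.

\begin{lemma}\label{Lapp}
For every $K$ there are $u,\rho,Y,h$ with $h(t_0)=h^*(t_0)$ and
\[
u-u^*,\ \rho-\rho^0,\ Y-Y^*\in\mu\cC^1,\qquad h-h^*\in\mu\cC^0,
\]
which satisfy the first two equations of \eqref{layer} exactly and the last two up to $\mu^K\cC^0$.
\end{lemma}

\begin{proof}
Suppose that the four residuals are in $\mu^k\cC^0$, and that the third is in $\mu^k\cC^1$. This holds with $k=1$ for $(u^*,\rho^0,Y^*,h^*)$. We correct them with the linearization of the system with $\mu=0$ at this state.

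The fourth equation determines $\tilde\Pi$ up to a function $q(t,x)$. The third and the first give $\tilde u$ and $\tilde h$, with zero initial data. The second gives $\tilde Y_\lambda$, whose mean in $\lambda$ must vanish. This condition is \eqref{lin0} with $(u^*,h^*)$ in place of $(u^0,h^0)$, up to $O(\mu q)$, and with a known $G=O(\mu^k)$.

The two pairs of coefficients differ by $O(\mu)$ in $L^1_\lambda C^j_{t,x}$ for every $j$. We take $q$ from \eqref{lin0} itself and subtract the remaining mean, which is $O(\mu^{k+1})$. The corrections $\tilde u,\tilde\Pi,\tilde Y$ lie in $\mu^k\cC^1$, and $\tilde h$ lies in $\mu^k\cC^0$. All neglected terms carry one more factor $\mu$, which completes the induction.

After $K+1$ steps, solve the first equation exactly for $h$ and redefine $\rho=h/Y_\lambda$.
\end{proof}

From now on $(\rho,\bu)$ is this approximate solution. It satisfies the continuity equation exactly, and $D\bu+\nabla\Pi=\br$. The residual $\br$ is $O(\ell^K)$ in $C^6$ if $K$ is large. The derivatives of $\rho$, $\bu$, the particle flow and its inverse are polynomially bounded. \emph{All exponents in $\ell^{\pm C}$ below are independent of $K$}, which is chosen last.

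Let subscripts on $\Pi$ denote derivatives in the coordinates $(x,Y)$. Up to the residual, $\Pi_Y=-\mu D^2Y\in\mu\cC^1$. Hence
\begin{equation}\label{hess}
\Pi_{xx}-\Pi^0_{xx},\ \Pi_{xY},\ \Pi_{YY}\in\mu\cC^0 .
\end{equation}
In the physical coordinates $(t,x,y)$ we have
\begin{equation}\label{slow}
|\partial_t\bu|+|\partial_x\bu|+|\dv\bu|+|\partial_tc|+|\nabla c|\leq C,
\end{equation}
and the vertical velocity is $O(\ell)$.

\section{A priori estimates}\label{s5}
In this section integrals in $y$ are divided by the period.

\subsection{High frequency estimate}
In the variable $Z=(\bu,3c)$, system \eqref{isen} is symmetric and quadratic:
\[
\partial_tZ+\bu\cdot\nabla Z+cB(\nabla)Z=0,\qquad
B(\bk)=\begin{pmatrix}0&\bk\\ \bk^T&0\end{pmatrix}.
\]
For $Z+W$ it reads
\begin{equation}\label{pert}
\cL W+\mathcal N(W,\nabla W)=-(\br,0),
\end{equation}
where $\cL$ is the linearized operator. Let $P=\chi(\nabla/N)^2$, where $\chi$ is a smooth radial Fourier cutoff which equals one on the unit ball and vanishes outside the ball of radius two. We show that damping polynomially many Fourier modes removes all exponential growth. Such a damping is also used in data assimilation \cite{AOT}.

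\begin{lemma}\label{Lhigh}
There are polynomially bounded $\Lambda$ and $N$ such that, for integers $|s|\leq6$, solutions of $\cL W+\Lambda PW=g$ satisfy
\begin{equation}\label{high}
\|W\|_{L^\infty H^s}\leq\ell^{-C}\big(\|W(t_0)\|_{H^s}+\|g\|_{L^2H^s}\big).
\end{equation}
For $s=0,4$ this remains true if $\mathcal N(W',\nabla W)$ is added to the equation, provided that $\|W'\|_{L^\infty H^4}\leq\ell^{C}$.
\end{lemma}

\begin{proof}
Let $n=\bk/|\bk|$. The principal symbol has the simple eigenvalues $\omega_0=\bu\cdot\bk$ and $\omega_\pm=\bu\cdot\bk\pm c|\bk|$. The eigenvectors are $\mathsf e_0=(n^\perp,0)$ and $\mathsf e_\pm=(n,\pm1)/\sqrt2$. They do not depend on $Z$.

By \eqref{slow}, the only large coefficient of order zero in $\cL$ is the block $E=\nabla\bu$. With $\mathfrak s=n\cdot(\nabla\bu)n$,
\[
\mathsf e_\pm\cdot E\mathsf e_\pm=\tfrac12\mathfrak s,\qquad
\mathsf e_0\cdot E\mathsf e_0=-\mathfrak s+O(1).
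\]
Let $d_j$ be the derivative along the bicharacteristics of $\omega_j$. Then $d_j\log|\bk|=-\mathfrak s+O(1)$.

Put $p_\pm=(\omega_\pm^2+k_1^2)^{1/2}$, where $k_1$ is the horizontal frequency. It is comparable with $|\bk|$. Since $d_\pm\omega_\pm=\partial_t\omega_\pm$ and $d_\pm k_1=-\partial_x\omega_\pm$, estimate \eqref{slow} gives $d_\pm\log p_\pm=O(1)$. Let $p_0$ be the length of the pull-back of $\bk$ to time $t_0$ by the particle flow, so that $d_0p_0=0$. The weights
\[
s_\pm=|\bk|^{-1}p_\pm^{2s+1},\qquad s_0=|\bk|^2p_0^{2s-2}
\]
therefore satisfy
\begin{equation}\label{action}
d_js_j-2(\mathsf e_j\cdot E\mathsf e_j)s_j\leq Cs_j,
\end{equation}
with $C$ independent of $\ell$. This expresses the conservation of wave action \cite{BG} and of vorticity.

Let $S$ be self-adjoint with principal symbol $\sum s_j\mathsf e_j\otimes\mathsf e_j$. For $\cL W=0$, the derivative of $\langle SW,W\rangle$ is given by an operator of order $2s$. Because $\mathsf e_j$ depends only on $\bk$, the diagonal entries of its principal symbol are the left sides of \eqref{action}, up to $O(s_j)$. The eigenvalues are simple, so a correction of $S$ of order $2s-1$ cancels the other entries. After adding a polynomially large multiple of $\langle\nabla\rangle^{2s-1}$, G\aa rding's inequality gives
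\[
\ell^C\|W\|_{H^s}^2\leq\langle SW,W\rangle\leq\ell^{-C}\|W\|_{H^s}^2
\]
and, for the damped equation,
\[
\frac d{dt}\langle SW,W\rangle\leq C\langle SW,W\rangle+\ell^{-C}\|W\|_{H^{s-1/2}}^2
-2\Lambda\langle SPW,W\rangle+\ell^{-C}\|g\|_{H^s}^2 .
\]
With $W_N=\chi(\nabla/N)W$ we have
\begin{align*}
\langle SPW,W\rangle&\geq\ell^C\|W_N\|_{H^s}^2-\ell^{-C}N^{-1}\|W\|_{H^s}^2,\\
\|W\|_{H^{s-1/2}}^2&\leq2\|W_N\|_{H^s}^2+CN^{-1}\|W\|_{H^s}^2 .
\end{align*}
Choose first $\Lambda$ and then $N$. Gronwall's inequality proves \eqref{high}.

The principal symbol of $S$ also commutes with that of $\mathcal N(W',\nabla)$. For $s=0$, Calder\'on's commutator estimate bounds the additional term by $\ell^{-C}\|W'\|_{H^4}\|W\|^2$. For $s=4$ we first commute with $(1-\Delta)^2$ and argue in the same way.
\end{proof}

\subsection{The displacement equation}
For a vector field $\xi$ put
\[
q=-\Pi'\dv(\rho\xi),\qquad \cJ\xi=D^2\xi+(\nabla^2\Pi)\xi+\nabla q,\qquad
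\mathcal T\xi=(D\xi-\xi\cdot\nabla\bu,\ q/c).
\]
The continuity equation gives
\begin{equation}\label{LT}
\cL\mathcal T\xi=(\cJ\xi-\xi\cdot\nabla\br,\ 0),
\end{equation}
and it shows that $\cJ$ is symmetric for the weight $\rho$. Write $\xi=(\xi_1,\ell\eta)$ and
\[
z=(z_1,z_2)=\big(h\xi_1,\ \rho(\eta-Y_x\xi_1)\big),\qquad b=h/c^2.
\]
In the coordinates $(t,x,\lambda)$, $0\leq\lambda\leq1$, we have
\begin{equation}\label{constr}
bq+\partial_xz_1+\partial_\lambda z_2=0,\qquad z_2|_{\lambda=0,1}=0.
\end{equation}
The quadratic form of $-\cJ$ is
\begin{equation}\label{form}
\cB_\mu=\int h\big\{|D\xi_1|^2+\mu|D\eta|^2-\Pi_{xx}\xi_1^2-2\Pi_{xY}\xi_1\eta-\Pi_{YY}\eta^2\big\}-\int bq^2 .
\end{equation}
We use the same letter for the associated bilinear form.

A \emph{test field} is a smooth $\xi$ which vanishes near $t_0$ and $t_1$. Let $K_1$ be a large exponent, to be fixed in Proposition \ref{Pgen}. A test field is a \emph{quasimode} if
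\[
\|\xi\|=1,\qquad\|\cJ\xi\|_{L^2H^2}\leq\ell^{K_1}.
\]
We measure its horizontal and vertical parts by
\[
\cH=\|q\|+\|D\xi_1\|,\qquad\cV=\|D\eta\|.
\]
Poincar\'e's inequality along trajectories gives $\|\xi_1\|\leq C\cH$ and $\|\eta\|\leq C\cV$. In particular $\cH+\cV\geq1/C$.

\begin{lemma}\label{Lreg}
Quasimodes are polynomially bounded in $H^2$ in space and time, with an exponent independent of $K_1$.
\end{lemma}

\begin{proof}
Apply \eqref{high} with $s=2$ to $W=\mathcal T\xi$, using \eqref{LT} and regarding $\Lambda PW$ as a source. This gives
\[
\|W\|_{L^\infty H^2}\leq\ell^{-C}\big(\|\xi\|_{H^1}+1+\ell^K\|\xi\|_{H^2}\big).
\]
Integrate the definition of $\mathcal T$ along trajectories, and use the equations for the time derivatives. Then $\|\xi\|_{H^2}$ obeys the same bound. We conclude by interpolation.
\end{proof}

\subsection{Estimate on the horizontal part}
The next lemma says that a sound wave which travels along the layers cannot be created or absorbed.

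\begin{lemma}\label{Lhor}
As $\ell\to0$, one has $\cH/\cV\to0$ uniformly over all quasimodes.
\end{lemma}

\begin{proof}
Otherwise, after normalization, there is a sequence with $\ell\to0$, $\cH=1$ and $\cV\leq C$. Thus $z$, $Dz$ and $q$ are bounded in $L^2$. In this proof $H^s$ stands for $L^2_\lambda H^s_{t,x}$. By \eqref{hess}, \eqref{constr} and \eqref{form},
\begin{equation}\label{formz}
\cB_\mu(z,z')=\langle GDz,Dz'\rangle+\mathcal Q(z,z')+\langle q,\partial_xz_1'+\partial_\lambda z_2'\rangle .
\end{equation}
Here $G=\operatorname{diag}(1/h,0)+O(\mu)$ is symmetric. Each term of $\mathcal Q$ contains at most one $D$, and it carries a factor $\mu$ if it contains $z_2$ or $z_2'$. These bounds persist under differentiation in $(t,x)$. The left side is $O(\ell^{K_1}\|z'\|)$. Consequently
\begin{equation}\label{eqs}
q_x+D\big(Dz_1/h+O(\mu)\big)=O(1),\qquad q_\lambda=D\,O(\mu)+O(\mu),
\end{equation}
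where the symbols $O$ refer to $L^2$.

\smallskip
\emph{Step 1: low frequencies.} By the second equation, $q-\int_0^1q\,d\lambda\to0$ in $H^{-1}$. Along a subsequence, $q$ therefore converges in $H^{-1}$ to a function of $(t,x)$. The weak limits satisfy
\[
(\partial_t+u^0\partial_x)^2\xi_1+\Pi^0_{xx}\xi_1+q_x=0,\qquad
q=-\Pi'(\rho^0)\,\partial_x\int_0^1h^0\xi_1\,d\lambda,
\]
and they vanish for $t<t_0$. Then $\tilde u=(\partial_t+u^0\partial_x-u^0_x)\xi_1$ and $\tilde h=-(h^0\xi_1)_x$ solve \eqref{lin0} with $G=0$. Hence $q\to0$ in $H^{-1}$. The horizontal equation is an ordinary differential equation for $z_1$ along trajectories, and its source now tends to zero in $H^{-2}$. So $z_1\to0$ in $H^{-2}$.

\smallskip
\emph{Step 2: frequencies away from the sound cone.} We use pseudodifferential operators in $(t,x)$, with dual variables $(\omega,k)$ and with $\lambda$ as a parameter. The coefficients are extended smoothly beyond $I$. Put $\sigma=\omega+uk$. A remainder which is bounded in $H^1$ and tends to zero in $H^{-3}$ tends to zero in $L^2$.

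Let $e$ be a symbol of order zero with $|e|\leq1$. If it is supported in $|\sigma|\leq\epsilon|k|$, the first equation of \eqref{eqs} gives
\begin{equation}\label{res}
\limsup\|\Op(e)q\|\leq C\epsilon.
\end{equation}
If $e$ vanishes near $\sigma=0$, then $\Op(e)z$ is bounded in $H^1$, and the same equation gives
\begin{equation}\label{slave}
\Op(e)Dz_1=-\Op(hek/\sigma)q+o(1).
\end{equation}

Let $A$ have order at most one, be uniformly Lipschitz in $\lambda$, and vanish microlocally near $\sigma=0$. By Lemma \ref{Lreg} we may take $z'=Az$ in \eqref{formz}, if $K_1$ is large. With $A_x=[\partial_x,A]$ and $A_\lambda=[\partial_\lambda,A]$, we get
\begin{equation}\label{mult}
\langle GDz,DAz\rangle+\mathcal Q(z,Az)-\langle q,A(bq)\rangle+\langle q,A_xz_1+A_\lambda z_2\rangle\to0 .
\end{equation}
Suppose first that $A=\Op(a)$ has order zero. The second and fourth terms tend to zero by Step 1. With \eqref{slave} we find
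\[
\big\langle\Op\big(ah(k^2\sigma^{-2}-c^{-2})\big)q,q\big\rangle\to0.
\]
For a real $e$ which is Lipschitz in $\lambda$ and vanishes near $\sigma=0$ and $\sigma=\pm ck$, take $a=e^2(k^2\sigma^{-2}-c^{-2})^{-1}$. It follows that $\Op(e)q\to0$. Combining this with \eqref{res},
\begin{equation}\label{ell}
\Op(e)q\to0\quad\text{whenever $e$ vanishes near $\sigma=\pm ck$.}
\end{equation}

\smallskip
\emph{Step 3: the sound cone.} Let $\chi_1\in C_c^\infty(\R\setminus\{0\})$ be odd and equal to one near $1$. Put $a=|k|\chi_1(\sigma/(c|k|))$. Let $A$ be real and antisymmetric, with principal symbol $ie^{-\gamma t}a$.

Near the sound cone $a=\pm|k|$ does not depend on $\lambda$. Hence $\langle q,A_\lambda z_2\rangle\to0$ by \eqref{ell}. By antisymmetry, $\langle GDz,ADz\rangle$ and $\langle q,A(bq)\rangle$ are given by commutators of order zero. These involve only frequency derivatives of $a$, so they produce no factor $\gamma$. In $\mathcal Q(z,Az)$ we move $D$ onto the first argument. All terms with a factor $\mu$ then tend to zero.

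The factor $\gamma$ appears only in $\langle GDz,[D,A]z\rangle$. Express $z_1$ through $Dz_1$ on the support of $a$, and use \eqref{slave}. Then \eqref{mult} becomes
\[
\big\langle\Op\big(e^{-\gamma t}(\gamma hak^2\sigma^{-3}+p)\big)q,q\big\rangle\to0,
\]
where $p$ is a bounded symbol of order zero which does not depend on $\gamma$. On the sound cone $ak^2\sigma^{-3}=c^{-3}$. For large fixed $\gamma$, G\aa rding's inequality and \eqref{ell} give $\|q\|\to0$.

\smallskip
\emph{Step 4: conclusion.} Since $\cB_\mu(z,z)\to0$, we obtain
\[
\int h(|D\xi_1|^2-\Pi_{xx}\xi_1^2)\to0.
\]
For any positive $j$ and any $f$ vanishing at $t_0$ and $t_1$, the continuity equation gives
\begin{equation}\label{jacobi}
\int h\Big(|Df|^2+\frac{D^2j}jf^2\Big)=\int hj^2|D(f/j)|^2 .
\end{equation}
Let $X(t,x_0,\lambda)$ be the flow of $u$, and take $j=\partial_{x_0}X$. It is bounded above and below, and $D^2j+\Pi_{xx}j=O(\mu)$. So $\|D\xi_1\|\to0$, which contradicts $\cH=1$.
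\end{proof}

\subsection{Estimate on the vertical part}
To compare different values of $\mu$, we use the particle labels $(x_0,\lambda)$ and represent a test field by $\zeta(t,x_0,\lambda)$, where
\[
(\xi_1,\eta)=\zeta\cdot\nabla_{x_0,\lambda}\big(X,\ Y(t,X,\lambda)\big).
\]
In these variables $D=\partial_t$, and the measure $h\,dx\,d\lambda=h^*(t_0)\,dx_0\,d\lambda$ does not depend on $\mu$. As forms on $H^1$, $\cB_\mu$ and its first two derivatives in $\mu$ at fixed $\zeta$ are polynomially bounded.

\begin{lemma}\label{Lver}
For small $\ell$, every quasimode satisfies $\partial_\mu\cB_\mu(\zeta,\zeta)\geq1/C$.
\end{lemma}

\begin{proof}
By Lemma \ref{Lapp}, $\partial_\mu(\xi_1,\eta)$ is obtained from $(\xi_1,\eta)$ by a matrix which is bounded together with its time derivative. Also $\partial_\mu q=O(|q|)$, since $q=-c^2\dv(h^*(t_0)\zeta)/h^*(t_0)$. From \eqref{hess}, \eqref{form} and Lemma \ref{Lhor},
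\[
\partial_\mu\cB_\mu(\zeta,\zeta)=\int h\Big(|D\eta|^2+\frac{\partial_\lambda D^2Y}{Y_\lambda}\eta^2\Big)+o(\cV^2).
\]
We have $[\partial_\lambda,D]=u_\lambda\partial_x$ and $u_\lambda=\mathsf u_\beta\beta^*_\lambda+O(\mu)$. Therefore
\[
\partial_\lambda D^2Y=D^2Y_\lambda+O(\beta^*_\lambda+\mu),\qquad 0\leq\beta^*_\lambda\leq C(u_\lambda+C\mu).
\]
By \eqref{jacobi} with $j=Y_\lambda$, it remains to show that $\int u_\lambda\eta^2=o(\cV^2)$.

Let $\psi=-\int_0^\lambda z_1$. By \eqref{constr}, $\psi_x=z_2+\int_0^\lambda bq$. Thus $\psi_x=\rho\eta+O(\cH)$ and $\psi_x|_{\lambda=1}=O(\cH)$ in $L^2$. Integration by parts gives
\begin{gather*}
\int u_\lambda\psi_x^2=2\int\psi_xDz_1+\int_{\lambda=1}\psi_x(\psi_t+u\psi_x),\\
(\psi_t+u\psi_x)|_{\lambda=1}=\int_0^1(u_\lambda\psi_x-Dz_1)\,d\lambda .
\end{gather*}
Hence $|\int u_\lambda\psi_x^2|\leq C\cH(\cH+\cV)=o(\cV^2)$. Since $u_\lambda\geq-C\mu$, the claim follows.
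\end{proof}

\subsection{Estimate for most layer thicknesses}

\begin{proposition}\label{Pgen}
There is $K_1$ such that, for small $\ell_0$ and for all $\ell\in[\ell_0,2\ell_0]$ outside a set of measure $\ell_0^3$, every test field satisfies
\begin{equation}\label{AP}
\|\xi\|\leq\ell^{-K_1}\|\cJ\xi\|_{L^2H^2}.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $\mu_1,\dots,\mu_n$ admit quasimodes $\zeta_i$, lie in an interval of length $\Delta_1$, and are $\Delta_2$-separated. Both $\cB_{\mu_i}(\zeta_i,\zeta_j)$ and $\cB_{\mu_j}(\zeta_i,\zeta_j)$ are $O(\ell^{K_1-C})$. Subtract them, and put $\Gamma_{ij}=\partial_\mu\cB_{\mu_1}(\zeta_i,\zeta_j)$. With Lemmas \ref{Lreg} and \ref{Lver} we obtain
\[
|\Gamma_{ij}|\leq\ell^{-C}(\Delta_1+\ell^{K_1}/\Delta_2)\quad(i\neq j),\qquad
\Gamma_{ii}\geq C^{-1}-\ell^{-C}\Delta_1 .
\]

By Lemma \ref{Lreg}, $\Gamma_{ij}=\langle f_i,g_j\rangle$, where $f_i$ and $g_j$ are polynomially bounded in $H^1$ of a fixed three-dimensional box. Project them on the frequencies at most $J$. This changes each entry by at most $\ell^{-C}J^{-2}$, and the new matrix has rank at most $CJ^3$.

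Take $\Delta_1=J^{-2}$ and assume $\ell^{K_1}\leq\Delta_1\Delta_2$. Divide each row by its diagonal entry. The other entries are then at most $\epsilon=\ell^{-C}J^{-2}$. The rank of a matrix is at least its squared trace divided by its squared Hilbert--Schmidt norm. So
\[
\tfrac12\min(n,\epsilon^{-2})\leq\frac n{1+n\epsilon^2}\leq CJ^3 .
\]
Choose for $J$ a power of $1/\ell_0$ so large that $\epsilon^{-2}>2CJ^3$. Then $n\leq2CJ^3$.

In each interval of length $\Delta_1$, the values of $\mu$ which admit a quasimode thus have measure at most $4CJ^3\Delta_2$. Take $\Delta_2=\ell_0^5J^{-3}\Delta_1$, and then $K_1$ large.
\end{proof}

\section{Proof of the main results}\label{s6}

\subsection{Proof of Theorem \ref{T2}}
Let $\ell$ be small and satisfy \eqref{AP}. We first find a small smooth solution of \eqref{pert}.

Let $\mathcal Y$ be the space of $L^2$ functions with spatial frequencies at most $2N$. For $p=(W_0,g)\in H^4\times\mathcal Y$, solve
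\begin{equation}\label{damped}
\cL W+\Lambda PW+\mathcal N(W,\nabla W)=g-(\br,0),\qquad W(t_0)=W_0,
\end{equation}
and put $\mathcal K(p)=g-\Lambda PW\in\mathcal Y$. A zero of $\mathcal K$ gives a solution of \eqref{pert}. Let $\mathcal K_0$ be the linear map defined in the same way without $\mathcal N$ and $\br$.

By Lemma \ref{Lhigh} and a continuity argument, if $\|p\|\leq\ell^C$ then \eqref{damped} has a solution on $I$, and
\[
\|W\|_{L^\infty H^4}\leq\ell^{-C}(\|p\|+\ell^K).
\]
The estimate with $s=0$ shows that $p\mapsto W\in L^\infty L^2$ has a polynomially bounded Lipschitz constant. Now treat the difference of the quadratic terms as a source in $H^{-1}$. This gives
\begin{equation}\label{lip}
\|\mathcal K(p)-\mathcal K(p')-\mathcal K_0(p-p')\|
\leq\ell^{-C}(\|p\|+\|p'\|+\ell^K)\|p-p'\|.
\end{equation}

We claim that for every $f\in\mathcal Y$ there is $p$, with $W_0$ in a fixed space of trigonometric polynomials, such that
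\begin{equation}\label{right}
\|p\|\leq\ell^{-C}\|f\|,\qquad\|\mathcal K_0p-f\|\leq\tfrac14\|f\|.
\end{equation}
Let $f=(f',f'')$ have norm one. Solve $Dr+\frac13r\dv\bu=f''$ with zero data, so that $\cL(0,r)=(\nabla(cr),f'')$. By \eqref{AP}, the symmetry of $\cJ$ and the Hahn--Banach theorem, there is $\xi\in L^2H^{-2}$ with
\[
\cJ\xi=f'-\nabla(cr).
\]
This equation gives $\partial_t(\partial_t\xi+2\bu\cdot\nabla\xi)\in L^2H^{-4}$, and hence $\partial_t\xi\in L^2H^{-4}$. So $W^\sharp=(0,r)+\mathcal T\xi$ lies in $L^2H^{-4}$. By \eqref{LT},
\[
\cL W^\sharp=f-(\xi\cdot\nabla\br,0),
\]
and in particular $W^\sharp(t_0)\in H^{-5}$. All these norms are polynomially bounded.

Let $g=f+\Lambda PW^\sharp$, and let $W_0$ be the part of $W^\sharp(t_0)$ with frequencies at most $N_1$. For the solution $W$ of the damped linear problem, \eqref{high} gives
\[
\|W-W^\sharp\|_{L^\infty H^{-6}}\leq\ell^{-C}(N_1^{-1}+\ell^K).
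\]
Since $\mathcal K_0p-f=\Lambda P(W^\sharp-W)$, a polynomially large $N_1$ proves \eqref{right}.

Now fix $K$ large. We have $\|\mathcal K(0)\|\leq\ell^{K-C}$. Starting from $p_0=0$, let $p_{k+1}-p_k$ be given by \eqref{right} with $f=-\mathcal K(p_k)$. By \eqref{lip} and induction,
\[
\|\mathcal K(p_{k+1})\|\leq\tfrac12\|\mathcal K(p_k)\|,\qquad\|p_k\|\leq\ell^{K-C}.
\]
The limit is a zero of $\mathcal K$. The corresponding $Z+W$ solves \eqref{isen} exactly, and $\|W\|_{L^\infty}\leq\ell$. It has smooth data and stays in $H^4$, so it is smooth.

It remains to fit these flows on $\Omega_L$. The set of $L\in[1/B,B]$ for which $\ell=L/(2j)$ is excluded in Proposition \ref{Pgen} has measure $O(j^{-2})$. By the Borel--Cantelli lemma, for almost every $L$ all large $j$ are allowed. Since $dY=(h/\rho)\,d\lambda$, for these solutions $\Psi(\rho,\bu)$ converges weakly, as $j\to\infty$, to
\[
\int_0^1\Psi(\rho^0,u^0e_1)\frac{h^0}{\rho^0}\,d\lambda
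=\sum_{i=1}^2\frac{m_i}{\rho^0}\Psi(\rho^0,u_ie_1)+O(\delta).
\]
The convergence is uniform in $t$ for each continuous test function. Let $\delta\to0$ along a sequence, discard the countably many null sets of $L$, and extract a diagonal sequence. \qed

\subsection{Proof of Theorem \ref{T1}}
Apply Theorem \ref{T2} to the solutions of Lemma \ref{Lriem} and extract a diagonal sequence. Then undo the scaling. We obtain smooth, uniformly bounded solutions of \eqref{euler} on $[0,T]\times\Omega_L$ with $\theta^n=\theta_0(\rho^n/\rho_0)^{2/3}$.

Their Maxwellians $M^n$ are bounded by a fixed Gaussian in $v$. By \eqref{young} they converge weakly to \eqref{limit}. At $t=0$ the limiting Young measure is a Dirac mass, so $M^n(0)\to M^{\rm in}$ in measure.

For each $n$, Proposition \ref{Pkin} below provides $\ve_n\leq1/n$ and a nonnegative strong solution $F^n$ with
\[
|F^n(0)-M^n(0)|\leq\tfrac1nM^n(0),\qquad
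\sup_{[0,T]\times\Omega_L}\|\langle v\rangle^n(F^n-M^n)\|_{L^2_v}\leq\tfrac1n .
\]
Dominated convergence gives (i), and (ii) follows as well.

To prove (iii), let $\rho=m_1+m_2$ and $\rho\bar u=m_1u_1+m_2u_2$, and put $\mathcal R=\sum m_i(u_i-\bar u)^2$. The limit of the momentum balance is
\[
\partial_t(\rho\bar u)+\partial_x(\rho\bar u^2+\rho\theta+\mathcal R)=0.
\]
The pressure computed from the density, momentum and energy of $F$ is $\rho\theta+\mathcal R/3$. So \eqref{euler} would force $\partial_x\mathcal R=0$. But for every $t>0$, $\mathcal R$ is positive near $x=0$ and vanishes near $x=\pi/2$. \qed

\section{Appendix}
The flows above have large derivatives, so the theorem of \cite{DYY} does not apply to them. We prove the statement which we need. The joint use of a local and a global Maxwellian comes from \cite{Ca}; see \cite{LLXZ} for the Landau equation.

\begin{proposition}\label{Pkin}
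Let $M$ be the Maxwellian of a smooth solution of \eqref{euler} on $[0,T]\times\Omega_L$ which is independent of $x_3$ and has $\rho,\theta>0$. There is $\kappa>0$ such that, for small $\ve$, equation \eqref{landau} has a nonnegative strong solution on $[0,T]$ with
\[
|F(0)-M(0)|\leq C\sqrt\ve\,M(0),\qquad
\sup_{[0,T]\times\Omega_L}\|e^{\kappa|v|^2/2}(F-M)\|_{L^2_v}\leq C\ve .
\]
\end{proposition}

\begin{proof}
Let $\mathsf T=\partial_t+v\cdot\nabla$ and $L_MR=Q(M,R)+Q(R,M)$. Call a function microscopic if it is orthogonal to $1,v,|v|^2$.

\smallskip
\emph{Step 1: the expansion.} Let $F_1$ be the first Hilbert corrector. It solves $L_MF_1=\mathsf TM$, and its fluid part solves the linearized Euler system which makes $\mathsf TF_1$ microscopic. For microscopic products $pM$ with $p$ a polynomial, all velocity derivatives of $L_M^{-1}(pM)$ are $O(M^{1-\epsilon})$ for every $\epsilon>0$ \cite[Lemma 4.2]{DYY}. By Galilean invariance and scaling, the same holds for all derivatives of $F_1$.

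For $F=M+\ve F_1+R$, equation \eqref{landau} becomes
\begin{equation}\label{rem}
\mathsf TR=\frac1\ve L_MR+Q(F_1,R)+Q(R,F_1)+\frac1\ve Q(R,R)+\ve\{Q(F_1,F_1)-\mathsf TF_1\}.
\end{equation}
The right side and its space derivatives are microscopic.

\smallskip
\emph{Step 2: the weight.} Put $\psi=-\log M$, and let
\[
\fm=e^{-\varphi},\qquad\varphi=\chi\psi+(1-\chi)\kappa|v|^2 .
\]
Here $\chi$ is radial, equals one for $|v|\leq\ve^{-1/20}$, vanishes for $|v|\geq\ve^{-1/10}$, and satisfies $|\nabla_v\chi|\leq C/(|v||\log\ve|)$. For small $\kappa$ we have $M/C\leq\fm\leq Ce^{-\kappa|v|^2}$.

The matrix $a=\Phi*M$ has an eigenvalue comparable with $\langle v\rangle^{-3}$ in the direction $v-\bu$, and one comparable with $\langle v\rangle^{-1}$ on the orthogonal plane \cite{Guo}. Write $a[p]=ap\cdot p$. In this step and the next, gradients are taken in $v$. For $g=R/\sqrt\fm$ define
\[
|R|_0^2=\int g^2dv,\qquad|R|_1^2=\int\big(a[\nabla g]+\langle v\rangle^{-1}g^2\big)dv .
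\]
As in \cite{Guo}, we have
\begin{equation}\label{tri}
\Big|\int Q(G,R)\frac{R'}\fm\,dv\Big|\leq C\|\langle v\rangle^{10}G\|_{L^2_v}|R|_1|R'|_1 .
\end{equation}
Indeed, normalize $G$ and integrate by parts. One has $\Phi*|G|\leq Ca$ and $a[\nabla\varphi]\leq C\langle v\rangle^{-1}$. The drift $(\dv\Phi)*G$ is the sum of an $O(\langle v\rangle^{-2})$ function and a function in $\langle v\rangle^{-10}L^6$. The latter is handled by the Sobolev inequality.

\smallskip
\emph{Step 3: coercivity.} Let $R^\perp$ be the part of $R$ orthogonal to $\fm,v\fm,|v|^2\fm$ for $|\cdot|_0$. We claim that, for small $\ve$,
\begin{equation}\label{coer}
-\int L_MR^\perp\,\frac{R^\perp}\fm\,dv\geq C^{-1}|R^\perp|_1^2 .
\end{equation}
Since $Q(M,R)=\dv(a(\nabla R+R\nabla\psi))$,
\[
-\int Q(M,R)\frac R\fm\,dv=\int a[\nabla g]+\tfrac14\big(a[\nabla\psi]-a[\nabla(\psi-\varphi)]\big)g^2-4\pi Mg^2\,dv .
\]
Now $\nabla\psi-2\kappa v=(1-2\kappa\theta)\nabla\psi-2\kappa\bu$, and $\nabla\psi$ is an eigenvector of $a$. Where $\chi\neq1$ this gives
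\[
a[\nabla(\psi-\varphi)]\leq\big((1-2\kappa\theta)^2+C\kappa^2+o(1)\big)a[\nabla\psi].
\]
For small $\kappa$, the first two terms of the integrand therefore control $|R|_1^2$.

Suppose that \eqref{coer} fails along a sequence with $\ve\to0$ and $|R^\perp|_1=1$. We may assume that the parameters of $M$ converge and that $g$ converges weakly. By Rellich's theorem and the Gaussian decay of $\fm$, the terms $\int Mg^2$ and $\int Q(R^\perp,M)R^\perp/\fm$ pass to the limit. The weak limit is orthogonal to the kernel of $L_M$, and its dissipation is nonpositive. It is thus zero \cite{Guo}. Then these two terms tend to zero, and so does $|R^\perp|_1$. This contradiction proves \eqref{coer}.

\smallskip
\emph{Step 4: the energy estimate.} Let $R_\alpha=(\sqrt\ve\,\partial_{x,y})^\alpha R$, and define
\[
\mathcal E=\sum_{|\alpha|\leq2}\int_{\Omega_L}|R_\alpha|_0^2,\qquad
\mathcal D=\sum_{|\alpha|\leq2}\int_{\Omega_L}|R_\alpha^\perp|_1^2 .
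\]
Differentiate \eqref{rem} and multiply by $R_\alpha/\fm$. On the right side we may replace this factor by $R_\alpha^\perp/\fm$. Note that $|R_\alpha|_1\leq|R_\alpha^\perp|_1+C|R_\alpha|_0$.

The term $L_M(R_\alpha-R_\alpha^\perp)$ is exponentially small, since $\fm=M$ for $|v|\leq\ve^{-1/20}$. The transport of the weight satisfies $|\mathsf T\varphi|\leq C\chi\langle v\rangle^3$, and it contributes at most $C\mathcal E+C\ve^{-2/5}\mathcal D$.

By \eqref{tri}, the terms with $F_1$ and $R$, and the commutators with $L_M$, contribute at most $C\ve^{-1/2}(\mathcal E+\mathcal D)^{1/2}\mathcal D^{1/2}$. The Sobolev inequality in two dimensions costs a factor $\ve^{-1/2}$. The weight does not affect it, since $\sqrt\ve\,\partial_{x,y}\varphi$ and $\ve\,\partial^2_{x,y}\varphi$ are bounded multipliers for both norms. So the quadratic term contributes at most
\[
C\ve^{-3/2}\mathcal E^{1/2}(\mathcal E+\mathcal D)^{1/2}\mathcal D^{1/2}.
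\]
The source contributes at most $C\ve\mathcal D^{1/2}$. As long as $\mathcal E\leq\ve^{5/2}$, we conclude that
\begin{equation}\label{en}
\frac d{dt}\mathcal E+\frac1{C\ve}\mathcal D\leq C\mathcal E+C\ve^3 .
\end{equation}

Take $F(0)=M+\ve\chi_2F_1$, where $\chi_2$ cuts off smoothly at $|v|^2\sim B|\log\ve|$. For large $B$ we have $\mathcal E(0)\leq\ve^3$. The bound $|F_1|\leq CM^{1-\epsilon}$ with small $\epsilon$ gives $|F(0)-M|\leq C\sqrt\ve M$, so $F(0)\geq0$.

For fixed $\ve$, a local nonnegative solution is obtained as in \cite{Guo} from the iteration $\mathsf TF^{k+1}=\ve^{-1}Q(F^k,F^{k+1})$. Indeed, by Step 3 and \eqref{tri}, $-Q(F^k,\cdot)$ is coercive up to $|\cdot|_0^2$ while $F^k-M$ is small. By \eqref{en} the solution continues to $[0,T]$ with $\mathcal E\leq C\ve^3$. The Sobolev inequality gives $\sup|R|_0\leq C\ve$, which ends the proof.
\end{proof}

\begin{thebibliography}{99}
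\small
\bibitem{AKKMM} H. Al Baba, C. Klingenberg, O. Kreml, V. M\'acha, S. Markfelder, Nonuniqueness of admissible weak solution to the Riemann problem for the full Euler system in two dimensions, SIAM J. Math. Anal. 52 (2020).
\bibitem{ABN} D. Albritton, J. Bedrossian, M. Novack, Kinetic shock profiles for the Landau equation, preprint (2024).
\bibitem{AOT} A. Azouani, E. Olson, E. S. Titi, Continuous data assimilation using general interpolant observables, J. Nonlinear Sci. 24 (2014).
\bibitem{BB} C. Bardos, N. Besse, The Cauchy problem for the Vlasov--Dirac--Benney equation and related issues in fluid mechanics and semi-classical limits, Kinet. Relat. Models 6 (2013).
\bibitem{BGL} C. Bardos, F. Golse, D. Levermore, Fluid dynamic limits of kinetic equations I, J. Stat. Phys. 63 (1991).
\bibitem{Be} D. J. Benney, Some properties of long nonlinear waves, Stud. Appl. Math. 52 (1973).
\bibitem{BG} F. P. Bretherton, C. J. R. Garrett, Wavetrains in inhomogeneous moving media, Proc. Roy. Soc. A 302 (1968).
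\bibitem{Ca} R. E. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, Comm. Pure Appl. Math. 33 (1980).
\bibitem{CDK} E. Chiodaroli, C. De Lellis, O. Kreml, Global ill-posedness of the isentropic system of gas dynamics, Comm. Pure Appl. Math. 68 (2015).
\bibitem{DM} R. J. DiPerna, A. J. Majda, Oscillations and concentrations in weak solutions of the incompressible fluid equations, Comm. Math. Phys. 108 (1987).
\bibitem{DYY} R.-J. Duan, D.-C. Yang, H.-J. Yu, Compressible fluid limit for smooth solutions to the Landau equation, arXiv:2207.01184.
\bibitem{El} V. Elling, The carbuncle phenomenon is incurable, Acta Math. Sci. 29 (2009).
\bibitem{FKMT} U. S. Fjordholm, R. K\"appeli, S. Mishra, E. Tadmor, Construction of approximate entropy measure-valued solutions for hyperbolic systems of conservation laws, Found. Comput. Math. 17 (2017).
\bibitem{FR} E. Frieman, M. Rotenberg, On hydromagnetic stability of stationary equilibria, Rev. Mod. Phys. 32 (1960).
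\bibitem{Gas} Gas dynamics from the Boltzmann equation, arXiv:2612.37304.
\bibitem{Guo} Y. Guo, The Landau equation in a periodic box, Comm. Math. Phys. 231 (2002).
\bibitem{GJJ} Y. Guo, J. Jang, N. Jiang, Acoustic limit for the Boltzmann equation in optimal scaling, Comm. Pure Appl. Math. 63 (2010).
\bibitem{HWWY} F. Huang, Y. Wang, Y. Wang, T. Yang, The limit of the Boltzmann equation to the Euler equations for Riemann problems, SIAM J. Math. Anal. 45 (2013).
\bibitem{KV} M.-J. Kang, A. F. Vasseur, Uniqueness and stability of entropy shocks to the isentropic Euler system in a class of inviscid limits from a large family of Navier--Stokes systems, Invent. Math. 224 (2021).
\bibitem{LSW} D. Lafontaine, E. A. Spence, J. Wunsch, For most frequencies, strong trapping has a weak effect in frequency-domain scattering, Comm. Pure Appl. Math. 74 (2021).
\bibitem{LLXZ} Y. Lei, S. Liu, Q. Xiao, H. Zhao, Hilbert expansion for kinetic equations with non-relativistic Coulomb collision, arXiv:2209.15201.
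\bibitem{Ni} T. Nishida, Fluid dynamical limit of the nonlinear Boltzmann equation to the level of the compressible Euler equation, Comm. Math. Phys. 61 (1978).
\bibitem{SR} L. Saint-Raymond, Hydrodynamic Limits of the Boltzmann Equation, Lecture Notes in Math. 1971, Springer, 2009.
\bibitem{SW} H. B. Stewart, B. Wendroff, Two-phase flow: models and methods, J. Comput. Phys. 56 (1984).
\bibitem{Ta} M. E. Taylor, Pseudodifferential Operators and Nonlinear PDE, Birkh\"auser, 1991.
\bibitem{We} F. Wegner, Bounds on the density of states in disordered systems, Z. Phys. B 44 (1981).
\bibitem{Yu} S.-H. Yu, Hydrodynamic limits with shock waves of the Boltzmann equation, Comm. Pure Appl. Math. 58 (2005).
\bibitem{Za} V. E. Zakharov, Benney equations and quasiclassical approximation in the method of the inverse problem, Funct. Anal. Appl. 14 (1980).
\end{thebibliography}

\end{document}
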